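\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Ss}{\mathcal S}
\newcommand{\bF}{\mathbf F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{The critical density for stable sampling of spectrograms}
\author{Claude}
\date{Autonomous unpublished manuscript}

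\begin{document}

\begin{abstract}
We prove a sampling theorem with a sharp Nyquist rate for the phaseless short-time Fourier transform on $L^2(\R^d)$. Every uniformly discrete subset of $\R^{2d}$ of lower Beurling density greater than $2^{d+1}$ has an arbitrarily small perturbation on which the samples of a difference of two spectrograms control that difference everywhere, with every H\"older exponent below one. Equivalently, sampling raises the condition number $\kappa$ of any pair of signals to at most $C_\eps\kappa^{1+\eps}$. One set serves all signals, all $L^p$-norms and all windows that are a polynomial times the Gaussian. No uniformly discrete set of lower density less than $2^{d+1}$ has this property, and none attains the exponent one. The proof combines a second-order blow-up of pairs of entire functions with Warren's bound on sign patterns and the Lov\'asz local lemma.
\end{abstract}

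\maketitle

\section{Introduction}

\subsection{}
In ptychography and related imaging methods, a detector records the intensity of a wave at separated points and with limited precision. The standard model for such data is the spectrogram, the squared modulus of the short-time Fourier transform (STFT), sampled on a uniformly discrete set $\Ss$. A sampling theory for this problem has to say whether the data determine the signal, how errors in the data propagate, and how many samples per unit volume are needed. For linear measurements, such questions are answered by the density theorems for band-limited functions \cite{Landau} and for the Fock space \cite{Lyubarskii,Seip,SeipWallsten}.

For spectrograms, most of the work so far concerns the first question. Lattices never determine all signals in $L^2(\R)$ \cite{AW,GL22}. Suitable square-root lattices do \cite{GL25,CLS}, but their density is infinite. Grohs, Liehr and Rathmair \cite{GLR} found non-separated uniqueness sets in $\R^2$ of any density above $12$. Recently, de Dios Pont, Greilhuber, Liehr and Taylor \cite{DGLT} constructed uniformly discrete uniqueness sets in every dimension, for windows that are a polynomial times the Gaussian. Their paper is the starting point of the present one.

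The second question needs some care, since phase retrieval is not uniformly stable even when the whole spectrogram is known \cite{CCD,AG}. Stability depends on the signal, and the estimates that describe this dependence, such as those of \cite{GR,BDPRT}, use continuous measurements. Estimates from samples are available for signals in Gaussian shift-invariant spaces \cite{GL24}, and on grids adapted to the desired accuracy \cite{JR}. The most that can be asked of a fixed sampling set is that it retain whatever stability the continuous problem has. A finite-dimensional problem of this kind was posed by Freeman and Ghoreishi \cite{FG}.

We show that there are uniformly discrete sets which do this for all pairs of signals at once, up to an arbitrarily small and unavoidable loss. We also determine the density at which this becomes possible.

\subsection{}
For $f,w\in L^2(\R^d)$, write
\[
 V_wf(x,\omega)=\int_{\R^d}f(t)\overline{w(t-x)}e^{-2\pi i\omega\cdot t}\,dt .
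\]
As in \cite{DGLT}, we work with the class $\mathcal W$ of windows $w(t)=h(t)e^{-\pi|t|^2}$, where $h$ is a nonzero complex polynomial. It contains the Gaussian and all Hermite functions. We measure the distance between two signals modulo a global phase by
\[
 \rho(f,g)=\min_{|\sigma|=1}\|f-\sigma g\|_2\,\|f+\sigma g\|_2
 =\Big((\|f\|_2^2+\|g\|_2^2)^2-4|\langle f,g\rangle|^2\Big)^{1/2}.
\]
This is the trace norm of the operator $\langle\cdot,f\rangle f-\langle\cdot,g\rangle g$. A set $\Ss\subset\R^{2d}$ is \emph{uniformly discrete} if the distances between its points have a positive lower bound. Its \emph{lower Beurling density} is
\[
 D^-(\Ss)=\liminf_{r\to\infty}\ \inf_{z\in\R^{2d}}\frac{\#(\Ss\cap B_r(z))}{|B_r(z)|}.
\]

\subsection{}
For $1\le p\le\infty$ and $0<\theta\le1$, we consider the sampling inequality
\begin{equation}\label{eq:sampling}
 \big\||V_wf|^2-|V_wg|^2\big\|_{L^p(\R^{2d})}
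 \le C\,\big\||V_wf|^2-|V_wg|^2\big\|_{\ell^p(\Ss)}^{\theta}\;\rho(f,g)^{1-\theta}.
\end{equation}
We say that it \emph{holds} if one constant $C$ works for all $f,g\in L^2(\R^d)$.

\begin{theorem}[STFT version]\label{thm:main}
Let $d\ge1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Let $\Lambda\subset\R^{2d}$ be uniformly discrete with $D^-(\Lambda)>2^{d+1}$, and let $r_0>0$. By moving each point of $\Lambda$ a distance at most $r_0$, one can obtain a uniformly discrete set $\Ss$ such that \eqref{eq:sampling} holds for all $w\in\mathcal W$, all $p\in[1,\infty]$ and all $\theta\in(0,1)$.
\item If \eqref{eq:sampling} holds for a uniformly discrete set $\Ss$ and some $w\in\mathcal W$, $p\in[1,\infty]$ and $\theta\in(0,1)$, then
\[
 D^-(\Ss)\ge 2^{d+1}\Big(1+\sqrt{1/\theta-1}\Big)^{-2d}.
\]
In particular, if it holds for all $\theta<1$, then $D^-(\Ss)\ge2^{d+1}$.
\item With $\theta=1$, inequality \eqref{eq:sampling} fails for every uniformly discrete set, every $w\in\mathcal W$ and every $p\in[1,\infty]$.
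\end{enumerate}
\end{theorem}

To see what this means for the recovery of signals, define the continuous and the sampled condition number of a pair with $\rho(f,g)>0$ by
\[
 \kappa(f,g)=\frac{\rho(f,g)}{\||V_wf|^2-|V_wg|^2\|_{L^p(\R^{2d})}},\qquad
 \kappa_\Ss(f,g)=\frac{\rho(f,g)}{\||V_wf|^2-|V_wg|^2\|_{\ell^p(\Ss)}}.
\]

\begin{corollary}\label{cor:signals}
The set $\Ss$ in Theorem~\ref{thm:main}(a) can be chosen so that, for all $w\in\mathcal W$ and $p\in[1,\infty]$, the following estimates hold with constants independent of $f,g\in L^2(\R^d)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every $\eps>0$, we have $\kappa_\Ss(f,g)\le C_\eps\,\kappa(f,g)^{1+\eps}$.
\item If $\Pi$ is the orthogonal projection onto the span of finitely many Hermite functions and $\theta\in(0,1)$, then
\[
 \rho(\Pi f,\Pi g)\le C_{\Pi,\theta}\,\big\||V_wf|^2-|V_wg|^2\big\|_{\ell^\infty(\Ss)}^{\theta}\;\rho(f,g)^{1-\theta}.
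\]
\end{enumerate}
In particular, $|V_wf|$ on $\Ss$ determines every $f\in L^2(\R^d)$ up to a global phase.
\end{corollary}

By (i), every class of signals that can be recovered with a Lipschitz bound from the whole spectrogram can be recovered with a Lipschitz bound from the samples on $\Ss$. H\"older bounds on bounded classes transfer with an arbitrarily small loss in the exponent. Part (ii) requires no assumption on the signals.

\subsection{}\label{sec:fock}
We identify $(x,\omega)\in\R^{2d}$ with $z=x-i\omega\in\C^d$. Let $\F$ be the Fock space of entire functions with $\|F\|^2=\int_{\C^d}|F|^2e^{-\pi|z|^2}\,dz<\infty$. The Bargmann transform
\[
 \mathcal Bf(z)=2^{d/4}\int_{\R^d}f(t)e^{2\pi t\cdot z-\pi|t|^2-\pi z\cdot z/2}\,dt
\]
is unitary from $L^2(\R^d)$ onto $\F$ and maps Hermite functions to monomials \cite[Section 3.4]{Groechenig}. Consider the commuting operators $\D_j=\partial_{z_j}-\pi\bar z_j$. If a polynomial factor $k(t-x)$ is inserted in the integral, then $\D_j$ replaces $k(y)$ by $2\pi y_jk-\frac12\partial_jk$. By induction on the degree, every $w\in\mathcal W$ therefore has a nonzero polynomial $P$ with
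\[
 V_wf(x,\omega)=e^{-\pi ix\cdot\omega-\pi|z|^2/2}\,P(\D)\mathcal Bf(z).
\]
For entire functions $F,G$, put
\[
 H_P[F,G]=e^{-\pi|z|^2}\im\Big(P(\D)F\cdot\overline{P(\D)G}\Big),\qquad
 E[F,G]=e^{-\pi|z|^2}\big(|F|^2+|G|^2\big).
\]
We omit $[F,G]$ when the pair is clear. The case $P=1$ corresponds to the Gaussian window. If $F=i\mathcal B(f+\sigma g)$ and $G=\mathcal B(f-\sigma g)$ with $|\sigma|=1$, then $H_P=|V_wf|^2-|V_wg|^2$, and every pair in $\F$ arises in this way. Thus \eqref{eq:sampling} is equivalent to
\begin{equation}\label{eq:sampling_fock}
 \|H_P\|_{L^p}\le C\,\|H_P\|_{\ell^p(\Ss)}^\theta\,(\|F\|\,\|G\|)^{1-\theta}\qquad\text{for all }F,G\in\F.
\end{equation}

Two symmetries will be used throughout. The unitary operators $\tau_cF(z)=F(z+c)e^{-\pi z\cdot\bar c-\pi|c|^2/2}$ commute with each $\D_j$. Applying $\tau_c$ to both $F$ and $G$ replaces $H_P$ and $E$ by $H_P(\cdot+c)$ and $E(\cdot+c)$. A \emph{rotation} of the pair, meaning multiplication of the vector $\bF=(F,G)$ by a matrix in $SO(2)$, leaves $H_P$ and $E$ unchanged.

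Finally, the functions $J_{\alpha,\beta}=e^{-\pi|z|^2}\D^\alpha F\,\overline{\D^\beta G}$ satisfy
\begin{equation}\label{eq:ladder}
 \partial_{z_j}J_{\alpha,\beta}=J_{\alpha+e_j,\beta}-\pi\beta_jJ_{\alpha,\beta-e_j},\qquad
 \partial_{\bar z_j}J_{\alpha,\beta}=J_{\alpha,\beta+e_j}-\pi\alpha_jJ_{\alpha-e_j,\beta}.
\end{equation}
Hence each derivative of $H_P$ is bounded by a constant times a finite sum of terms $|J_{\alpha,\beta}|$. Conversely, each $J_{\alpha,\beta}$ is a fixed combination of derivatives of $J_{0,0}$. Using this for $(F,G)$ and for $(G,F)$, we get $H_P=\mathcal L_PH_1$, where $\mathcal L_P$ is a differential operator with constant coefficients depending only on $P$.

\subsection{}
Part (a) of Theorem~\ref{thm:main} follows from a pointwise estimate, which also shows that distant samples have little influence. Put $E^*(a)=\sup_{z}E(z)e^{-|z-a|}$.

\begin{theorem}[Fock version]\label{thm:fock}
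Let $\Lambda$ and $r_0$ be as in Theorem~\ref{thm:main}(a). There is a uniformly discrete set $\Ss=\{s_\lambda:\lambda\in\Lambda\}$ with $|s_\lambda-\lambda|\le r_0$ and the following property. For every polynomial $P\neq0$ and every $\theta\in(0,1)$ there is a constant $C$ such that
\begin{equation}\label{eq:pointwise}
 |H_1(a)|\le C\Big(\sup_{s\in\Ss}|H_P(s)|e^{-|s-a|}\Big)^{\theta}E^*(a)^{1-\theta}
\end{equation}
for all $F,G\in\F$ and all $a\in\C^d$.
\end{theorem}

The value $2^{d+1}$ is not the one predicted by counting parameters. About $4N$ intensities determine a vector in $\C^N$ \cite{BCE}, and $\F$ has one complex dimension per unit volume, which suggests the density $4$ in every dimension. For stable sampling this is correct only when $d=1$. The weight in $H_1$ is $e^{-\pi|z|^2}$ rather than $e^{-\pi|z|^2/2}$, and one of the two factors can use all of it. That factor then has $2^d$ complex dimensions per unit volume. The main task is to show that no cancellation between $F\bar G$ and $\bar FG$ produces more.

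The sets in Theorem~\ref{thm:main}(a) can be well separated. A ball of radius $\sqrt{d/(2\pi e)}$ in $\R^{2d}$ has volume less than $2^{-d}$. By the Minkowski--Hlawka theorem \cite[Chapter VI]{Cassels}, some lattice of density greater than $2^{d+1}$ has no nonzero point in this ball. Thus $\Ss$ can have separation $0.24\sqrt d$, compared with $10^{-7}\sqrt d$ in \cite{DGLT}. The sets constructed there lie on a lacunary sequence of annuli and have lower density zero, so by (b) they satisfy \eqref{eq:sampling} for no $\theta>0$. The existence of a single uniqueness set for all of $\mathcal W$ is stated without proof in \cite{DGLT}.

Our set $\Ss$ is not explicit, and the constants $C$ come from a compactness argument. Like Landau's theorem, part (b) is a statement about stability. We do not determine the least density of a set that gives uniqueness alone.

\subsection{}
In Section~\ref{sec:hitting} we construct $\Ss$ so that, at no location and no large scale, it fits inside a small sublevel set from a family with too few parameters. The idea of combining random points, Warren's theorem and a Remez inequality is taken from \cite{DGLT}. In Section~\ref{sec:local} we study a sequence of pairs that violates \eqref{eq:pointwise}. After two rescalings and a rotation, $F$ and $G$ are bounded by exponentials of two quadratic polynomials, and the product of these bounds gives the true size of $H_P$. The first rescaling is the usual passage to a limit set of subharmonic functions \cite{Azarin}. For other uses of Wronskians and of subharmonic limits in this problem, see \cite{GLR,CLS}. In Section~\ref{sec:proof} we show that such a pair is described by about $2^{d+1}$ real parameters per unit volume at most, which contradicts the choice of $\Ss$. The same section contains the proofs of (b) and (c).

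\section{A hitting property for sublevel sets}\label{sec:hitting}

Fix a uniformly discrete set $\Lambda\subset\C^d$, and let $r_0>0$ be less than a third of its separation. We write $\mathbb D^d$ for the open unit polydisc. For an integer $\ell\ge2$, a \emph{test of order $\ell$} consists of
\begin{itemize}[leftmargin=*]
\item a point $c\in\Z[i]^d$;
\item an invertible complex affine map $\Phi$ of $\C^d$, two holomorphic polynomials $h_1,h_2$ of degree at most two, and a real polynomial $Q$ on $\R^{2d}$ of degree at most two, such that all coefficients of $\Phi,h_1,h_2,Q$ lie in $\Z[i]$ and have modulus at most $\ell^4$;
\item integers $1\le n_{jk}\le\ell^4$, for $j=1,2$ and $k=1,\dots,d$.
\end{itemize}
Put $\Omega=\Phi(\mathbb D^d)$. The \emph{sublevel sets} of the test are the sets
\begin{equation}\label{eq:sublevel}
 X=\big\{z\in\Omega:|\widetilde H(z)|<e^{Q(\Phi^{-1}z)}\big\},\qquad
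 \widetilde H=H_P\big[(e^{h_1}T_1)\circ\Phi^{-1},\,(e^{h_2}T_2)\circ\Phi^{-1}\big].
\end{equation}
Here $P$ is any polynomial of degree at most $\ell$, and $T_j$ is any holomorphic polynomial whose degree in the $k$-th variable is less than $n_{jk}$ for each $k$. The number of real parameters in $(P,T_1,T_2)$ is
\begin{equation}\label{eq:N}
 N=2\binom{\ell+d}{d}+2\prod_{k}n_{1k}+2\prod_kn_{2k}.
\end{equation}
The test \emph{involves} $\lambda\in\Lambda$ if $\overline{B_{r_0}(\lambda)}\subset c+\Omega$. Let $m$ be the number of points it involves.

\begin{proposition}[Hitting property]\label{prop:hitting}
Let $\eps_0\in(0,1)$. There are constants $\eta,\ell_0>0$ and a set $\Ss=\{s_\lambda:\lambda\in\Lambda\}$ with $|s_\lambda-\lambda|\le r_0$ such that the following holds for every test of order $\ell\ge\ell_0$ with $N\le(1-\eps_0)m$. Every sublevel set $X$ that contains $(\Ss-c)\cap\Omega$ has measure $|X|>\eta m$.
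\end{proposition}

A VC-dimension bound would require $m$ to be a large multiple of $N$. To allow any ratio above one, we use symmetrization with a much larger second sample, as in the work of Koml\'os, Pach and Woeginger on $\eps$-nets \cite{KPW}.

\begin{lemma}[Sign pattern bound]\label{lem:warren}
Let $\Omega\subset\C^d$ be open, and let $Y:\R^N\times\Omega\to\R$ be continuous and a polynomial of degree at most $8$ in its first argument. Put $X_y=\{z\in\Omega:Y(y,z)<0\}$. Let $x_1,\dots,x_m$ be independent random points of $\Omega$ with laws $\nu_1,\dots,\nu_m$, where $m\ge N$, and let $k\ge2$ be an integer. Then
\[
 \mathbb P\Big[\text{for some }y,\ \textstyle\sum_i\nu_i(X_y)\le m/k\text{ and }x_1,\dots,x_m\in X_y\Big]\le600^mk^{N-m}.
\]
\end{lemma}

\begin{proof}
Call this event $\mathcal A$. It is an open subset of $\Omega^m$. Take an $m\times k$ array of independent points whose $i$-th row has law $\nu_i$ in each entry and whose first column is $x_1,\dots,x_m$. Let $\mathcal A'$ be the event that some $X_y$ contains the first column and at most $3m$ entries in total. This event is $\sigma$-compact, hence measurable. Fix a first column in $\mathcal A$ and a corresponding $y$. The expected number of other entries in $X_y$ is at most $m$, so Markov's inequality gives $\mathbb P[\mathcal A']\ge\frac12\mathbb P[\mathcal A]$.

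Warren's theorem \cite[Theorem 3]{Warren} states that $M\ge N$ real polynomials of degree at most $8$ in $N$ variables take at most $(32eM/N)^N$ sign patterns in $\{\pm1\}^M$. Hence the sets $X_y$ cut out at most $(32ekm/N)^N$ subsets of a fixed array. Zero values cause no difficulty: choose one $y$ for each subset and add a small positive constant to $Y$.

Now permute each row independently and uniformly at random. This preserves the law of the array. A fixed subset with $k_i$ entries in row $i$ and $\sum k_i\le3m$ contains the new first column with probability $\prod_i(k_i/k)\le(3/k)^m$. Since $(em/N)^N\le e^m$, we obtain
\[
 \mathbb P[\mathcal A]\le2\,(32ekm/N)^N(3/k)^m\le2\,(96e)^mk^{N-m}\le600^mk^{N-m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hitting}]
Choose an integer $k$ with $600k^{-\eps_0}\le e^{-2}$, and put $\eta=|B_{r_0}|/k$. Take the points $s_\lambda$ independent and uniformly distributed in the disjoint balls $\overline{B_{r_0}(\lambda)}$. For a test $\mathsf t$ of order $\ell\ge\ell_0$ with $N\le(1-\eps_0)m$, let $\mathcal A_{\mathsf t}$ be the event that some sublevel set with $|X|\le\eta m$ contains $s_\lambda-c$ for all $\lambda$ involved in $\mathsf t$. It suffices to avoid all these events.

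The function $\widetilde H(z)^2-e^{2Q(\Phi^{-1}z)}$ is a polynomial of degree at most $8$ in the $N$ parameters. If $|X|\le\eta m$, then $\sum_\lambda\mathbb P[s_\lambda-c\in X]\le m/k$. So Lemma~\ref{lem:warren} gives $\mathbb P[\mathcal A_{\mathsf t}]\le e^{-2m}$.

Put $\xi_{\mathsf t}=e^{-m}$, and note that $m\ge N\ge\ell$ by \eqref{eq:N}. A test of order $\ell$ involving $\lambda$ has $|c-\lambda|=O(\ell^4)$, so there are at most $\ell^{C}$ such tests, with $C$ depending only on $d$. Choose $\ell_0$ with $\sum_{\ell\ge\ell_0}\ell^Ce^{-\ell}\le\frac12$. Then, for each $\lambda$, the product of the numbers $1-\xi_{\mathsf t}$ over the tests under consideration that involve $\lambda$ is at least $\frac12$. Write $\mathsf t'\sim\mathsf t$ if the two tests involve a common point. The event $\mathcal A_{\mathsf t}$ is independent of the family of all $\mathcal A_{\mathsf t'}$ with $\mathsf t'\not\sim\mathsf t$, and
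\[
 \xi_{\mathsf t}\prod_{\mathsf t'\sim\mathsf t}(1-\xi_{\mathsf t'})\ge e^{-m}2^{-m}\ge\mathbb P[\mathcal A_{\mathsf t}].
\]
These are the hypotheses of the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, by which any finitely many of the events can be avoided simultaneously. The events are open subsets of the compact space $\prod_\lambda\overline{B_{r_0}(\lambda)}$, so all of them can be avoided.
\end{proof}

\section{Local structure of a difference of spectrograms}\label{sec:local}

Every real polynomial $q$ on $\C^d$ of degree at most two can be written as $q(z)=\frac\pi2\langle Az,z\rangle+\re h(z)$, with $A$ Hermitian and $h$ a holomorphic polynomial of degree at most two. We call $A$ the \emph{Hermitian part} of $q$. Note that $\Delta q=2\pi\tr A$. When dealing with sequences we often suppress the index $n$, and the symbols $O$ and $o$ refer to $n\to\infty$.

\begin{proposition}[Local structure]\label{prop:local}
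Let $\theta,\eps>0$, let $R_n\to\infty$, and let $(a_n)$ be a bounded sequence in $\C^d$. Suppose that the entire functions $F_n,G_n$ satisfy
\begin{equation}\label{eq:hyp}
 E[F_n,G_n](z)\le e^{|z-a_n|}\quad\text{for all }z,\qquad |H_1[F_n,G_n](a_n)|\ge e^{-\theta R_n^2}.
\end{equation}
After passing to a subsequence, there are a point $z_0$, real polynomials $q_1,q_2$ of degree at most two, and integers $\ell=\ell_n$ with $R^{2/3}\le\ell=o(R)$, with the following properties. Put
\[
 b=Rz_0,\qquad Q_j(z)=R^2q_j(z/R),\qquad \mu(z)=e^{Q_1(z)+Q_2(z)-\pi|z|^2},
\]
and let $L\ge1$ be any fixed number.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For large $n$, we have $\mu\ge e^{-(\theta+\eps)R^2}$ on $B_{L\ell}(b)$.
\item After a rotation of each pair, which may depend on $L$, we have uniformly on $B_{L\ell}(b)$
\[
 \log|F|\le Q_1+o(\ell^2),\qquad \log|G|\le Q_2+o(\ell^2).
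\]
\item The Hermitian parts $A_1,A_2$ of $q_1,q_2$ are positive semidefinite, and $\tr(A_1+A_2)\le2d(1+2\eps)$.
\item For every polynomial $P\ne0$ and every $\gamma>0$,
\[
 \big|\{z\in B_{L\ell}(b):|H_P(z)|\le\mu(z)e^{-\gamma\ell^2}\}\big|=o(\ell^{2d}).
\]
\end{enumerate}
\end{proposition}

The proof is organized around the rotation-invariant quantities
\[
 K=\im(F\bar G),\qquad W=(W_1,\dots,W_d),\quad W_j=G\,\partial_{z_j}F-F\,\partial_{z_j}G=G\,\D_jF-F\,\D_jG.
\]

\subsection{A lower bound for polynomial windows}
We first show that $H_P$ cannot be very flat at a point where $K$ or $W$ is large. For the Gaussian window this is immediate from the identity
\begin{equation}\label{eq:minor}
 |\partial_{z_j}K|^2-K\,\partial_{z_j}\partial_{\bar z_j}K=\tfrac14|W_j|^2 .
\end{equation}

\begin{lemma}\label{lem:jets}
For every polynomial $P\neq0$ there are an integer $k\ge1$ and a constant $C$ with the following property. Let $F,G$ be entire, and suppose that at a point $z$ we have $e^{-\pi|z|^2/2}|\D^\alpha F|\le M_1$ and $e^{-\pi|z|^2/2}|\D^\alpha G|\le M_2$ for all $|\alpha|\le k$, where $M_1,M_2>0$. Then, at that point,
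\[
 \bigg(\frac{e^{-\pi|z|^2}(|K|+|W|)}{M_1M_2}\bigg)^{k}\le C\max_{0\le j\le k}\frac{|\nabla^jH_P|}{M_1M_2}.
\]
\end{lemma}

\begin{proof}
We begin with a statement about formal power series. Let $\mathcal P=P(\partial_z-\pi\zeta)$ and $\widetilde{\mathcal P}=\bar P(\partial_\zeta-\pi z)$, where $\bar P$ has the conjugate coefficients. We claim that for $F,G\in\C[[z]]$ and $\widetilde F,\widetilde G\in\C[[\zeta]]$,
\begin{equation}\label{eq:formal}
 \mathcal PF\cdot\widetilde{\mathcal P}\widetilde G=\mathcal PG\cdot\widetilde{\mathcal P}\widetilde F
 \quad\Longrightarrow\quad F\widetilde G=G\widetilde F.
\end{equation}
The series $\mathcal PF$ is a polynomial in $\zeta$ whose top-degree part is $P_{\rm top}(-\pi\zeta)F$, where $P_{\rm top}$ is the top-degree part of $P$. So $\mathcal P$ is injective, and so is $\widetilde{\mathcal P}$. If one of the four series is zero, it follows that $F\widetilde G=G\widetilde F=0$. Assume that none is zero.

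Let $\mathbb K$ and $\widetilde{\mathbb K}$ be the fraction fields of $\C[[z]]$ and $\C[[\zeta]]$. They are linearly disjoint over $\C$ in the fraction field of $\C[[z,\zeta]]$, and therefore $\mathbb K(\zeta)\cap\widetilde{\mathbb K}(z)=\C(z,\zeta)$. Hence
\[
 \mathcal R=\mathcal PF/\mathcal PG=\widetilde{\mathcal P}\widetilde F/\widetilde{\mathcal P}\widetilde G
\]
is a rational function of $(z,\zeta)$. Comparing top-degree parts in $\zeta$ shows that $M=F/G$ is a rational function of $z$. Likewise $\widetilde M=\widetilde F/\widetilde G$ is a rational function of $\zeta$. By the Leibniz rule,
\[
 \mathcal R\cdot\mathcal PG=\mathcal P(MG)=\sum_\alpha\frac{(-\pi)^{-|\alpha|}}{\alpha!}\,\partial_z^\alpha M\cdot\partial_\zeta^\alpha\mathcal PG .
\]
Choose a $\C(z)$-linear map $\mathbb K\to\C(z)$ that sends $G$ to $1$. Clear the denominator of $\mathcal R$ and apply this map to the coefficients of the powers of $\zeta$. The image $Y\in\C(z)[\zeta]$ of $\mathcal PG$ is nonzero, and we obtain the finite sum
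\[
 \mathcal R-M=\sum_{\alpha\neq0}\frac{(-\pi)^{-|\alpha|}}{\alpha!}\,\partial_z^\alpha(M-\widetilde M)\,\frac{\partial_\zeta^\alpha Y}{Y}.
\]
Define the degree of a rational function of $(z,\zeta)$ as the total degree of the numerator minus that of the denominator. Each differentiation lowers it by at least one. Thus $\deg(\mathcal R-M)\le\deg(M-\widetilde M)-2$, and by symmetry the same bound holds for $\deg(\mathcal R-\widetilde M)$. Subtracting gives $\deg(M-\widetilde M)\le\deg(M-\widetilde M)-2$. So $M=\widetilde M$, which proves \eqref{eq:formal}.

Now regard the coefficients of the four series as indeterminates. Let $I$ be the ideal generated by the coefficients of $\mathcal PF\cdot\widetilde{\mathcal P}\widetilde G-\mathcal PG\cdot\widetilde{\mathcal P}\widetilde F$, and form $\widetilde W$ from $\widetilde F,\widetilde G$ as $W$ is formed from $F,G$. If $F\widetilde G=G\widetilde F$, then either $\widetilde F=\widetilde G=0$ or $F,G$ are linearly dependent. So by \eqref{eq:formal} the polynomials
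\[
 F(0)\widetilde G(0)-G(0)\widetilde F(0),\qquad W_j(0)\widetilde W_j(0)\quad(1\le j\le d)
\]
vanish on the zero set of $I$. The Nullstellensatz holds over $\C$ for countably many indeterminates \cite{Lang}. Hence a power of each of these polynomials is a finite combination of the generators of $I$, with polynomial coefficients.

To prove the lemma, we may apply $\tau_z$ and rescale, so that $z=0$ and $M_1=M_2=1$. Take $\widetilde F(\zeta)=\overline{F(\bar\zeta)}$ and $\widetilde G(\zeta)=\overline{G(\bar\zeta)}$. The generators of $I$ become the Taylor coefficients of $2ie^{\pi|z|^2}H_P$ in $(z,\bar z)$, and the polynomials above become $2iK(0)$ and $|W_j(0)|^2$. For large $k$, all coefficients of $F$ and $G$ that occur in these finitely many identities have modulus at most one. The asserted inequality follows, after increasing $k$ if necessary.
\end{proof}

\subsection{The two rescalings}
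We use two facts about subharmonic functions on $\R^{2d}$.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item A sequence of subharmonic functions that is locally uniformly bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $W^{1,1}_{\rm loc}$ to a subharmonic function \cite[Theorems 3.2.12 and 3.2.13]{Hormander}.
\item Let $v\not\equiv-\infty$ be subharmonic. For almost every $z_0$ there is a polynomial $q$ of degree at most two such that $r^{-2}(v-q)(z_0+r\,\cdot)\to0$ in $W^{1,1}_{\rm loc}$ as $r\to0$. It satisfies $q(z_0)=v(z_0)$ and $\nabla q(z_0)=\nabla v(z_0)$. Its Hessian is the approximate derivative of $\nabla v$ at $z_0$, and $\Delta q$ is the density $(\Delta v)_{\rm ac}(z_0)$ of the absolutely continuous part of $\Delta v$.
\end{enumerate}
In (S2), the convergence of the gradients is the $L^1$-differentiability of $\nabla v$ proved in \cite{ABC}. The convergence of the functions follows from it at Lebesgue points of $v$, by Poincar\'e's inequality on dyadic balls. The formula for $\Delta q$ is \cite[Theorem 1.1]{APR}. Recall also that the approximate derivative of a map vanishes almost everywhere on its zero set \cite[Section 2]{APR}.

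\begin{proof}[Proof of Proposition~\ref{prop:local}]
\emph{Step 1: the first rescaling.}
Put $\Psi=\max(|K|,R|W|)$. By \eqref{eq:minor}, $\Delta\log|K|=-|W|^2/K^2$ where $K\ne0$. It follows that $\log\Psi+|z|^2/R^2$ is subharmonic. Indeed, it is a maximum of two subharmonic functions on the open set $\{2|K|>R|W|\}$, it equals $\log(R|W|)+|z|^2/R^2$ on the open set $\{|K|<R|W|\}$, and it is $-\infty$ at all other points. With $|\bF|^2=|F|^2+|G|^2$, the functions
\[
 u_n(z)=R^{-2}\log|\bF(Rz)|,\qquad \psi_n(z)=R^{-2}\big(\log\Psi(Rz)+|z|^2\big)
\]
are therefore subharmonic. Cauchy's estimate gives $\Psi(z)\le CR\sup_{B_1(z)}|\bF|^2$. So by \eqref{eq:hyp}, both $2u_n$ and $\psi_n$ are at most $\pi|z|^2+o(1)$, locally uniformly, and both are at least $-\theta$ at the point $a_n/R$, which tends to $0$. By (S1), we may assume that $u_n\to u$ and $\psi_n\to\psi$ in $W^{1,1}_{\rm loc}$, with $u,\psi$ subharmonic. The sub-mean value inequality gives
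\[
 \psi(z)\le\pi|z|^2\quad\text{for all }z,\qquad\psi(0)\ge-\theta .
\]

\emph{Step 2: the choice of $z_0$.}
The upper semicontinuous function $v=\psi-\pi(1+\eps)|z|^2$ attains its maximum $v_*\ge-\theta$ at some point $z_*$. We claim that
\[
 Z=\{v>v_*-\eps\}\cap\{(\Delta v)_{\rm ac}<\eps\}
\]
has positive measure. Since $\Delta v\ge-C$, the mean of $v_*-v\ge0$ over $B_r(z_*)$ is $O(r^2)$. Hence the set $\{v>v_*-\eps\}$ has density one at $z_*$. If $Z$ were null, the measure $\Delta v$ would give positive mass to all small balls $B_r(z_*)$. The spherical means of $v$ around $z_*$ would then increase strictly from their limit $v_*$ at $r=0$, which is impossible.

Choose $z_0\in Z$ at which (S2) holds for $u$ and $\psi$, with polynomials $q_u$ and $q_\psi$. Put $q_2=q_u$ and $q_1=q_\psi-q_u$. Since $z_0\in Z$,
\begin{equation}\label{eq:z0}
 (q_1+q_2)(z_0)-\pi|z_0|^2>-\theta-\eps,\qquad 2\pi\tr(A_1+A_2)=\Delta q_\psi\le4\pi d(1+2\eps).
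\end{equation}
The approximate derivative of $\nabla(\psi-2u)$ vanishes almost everywhere on the zero set of $\nabla(\psi-2u)$. So we can also arrange that
\begin{equation}\label{eq:dichotomy}
 \text{either }\nabla(q_1-q_2)(z_0)\neq0,\text{ or }q_1-q_2\text{ is constant.}
\end{equation}

\emph{Step 3: the second rescaling.}
Choose integers $\ell\ge R^{2/3}$ such that $\ell/R\to0$ so slowly that the $W^{1,1}(B_1(z_0))$-norms of $u_n-u$ and $\psi_n-\psi$ are $o((\ell/R)^{2d+2})$. Then (i) follows from \eqref{eq:z0}. From now on we also use the variable $\xi$ defined by $z=b+\ell\xi$. By (S2), as functions of $\xi$,
\begin{equation}\label{eq:blowup}
 \chi:=\ell^{-2}(\log|\bF|-Q_2)\to0\ \text{ in }W^{1,1}_{\rm loc},\qquad
 \ell^{-2}(\log\Psi-Q_1-Q_2)\to0\ \text{ in }L^1_{\rm loc}.
\end{equation}
The Laplacians of these functions are uniformly bounded below. So the sub-mean value inequality on small balls gives, uniformly for bounded $\xi$,
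\begin{equation}\label{eq:upper}
 \log|\bF|\le Q_2+o(\ell^2),\qquad\log\Psi\le Q_1+Q_2+o(\ell^2).
\end{equation}
This proves the bound for $G$ in (ii), for any rotation.

\emph{Step 4: the bound for $F$.}
The ratio $|F|/|\bF|$ is the chordal distance from $[F:G]$ to $[0:1]$ in the projective line. Away from the zeros of $\bF$ it is locally Lipschitz, and
\begin{equation}\label{eq:chordal}
 \Big|\nabla_z\frac{|F|}{|\bF|}\Big|\le\frac{|W|}{|\bF|^2}\le\exp\big(\Gamma-2\ell^2\chi+o(\ell^2)\big),\qquad\Gamma:=Q_1-Q_2 .
\end{equation}
We will integrate this along segments on which $\Gamma$ is nondecreasing and $\chi$ is small. By \eqref{eq:dichotomy} there is a unit vector $\mathbf e$ with the following property. On any fixed ball in the $\xi$-space and for large $n$, the function $\Gamma$ is nondecreasing in all directions that form an angle at most $\pi/3$ with $\mathbf e$. We call an oriented segment with such a direction \emph{ascending}.

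Let $\omega(y,y')$ be the supremum of $|\chi|$ on the segment $[y,y']$ in the $\xi$-space. The function $\chi$ is continuous with values in $[-\infty,\infty)$ and smooth where it is finite. Hence
\[
 \omega(y,y')\le\int_0^1\big(|\chi|+|y'-y|\,|\nabla\chi|\big)\big((1-t)y+ty'\big)\,dt .
\]
Suppose that $y,y'$ are random points of a fixed ball, and that $(1-t)y+ty'$ has a probability density bounded uniformly in $t$. Then \eqref{eq:blowup} shows that $\mathbb E\,\omega(y,y')\to0$, at a rate that depends only on the ball and on the density bound.

Apply this to independent uniform points $y\in B_L(-10L\mathbf e)$ and $y'\in B_{2L}(0)$. All these segments $[y,y']$ are ascending. We obtain points $y_n\in B_L(-10L\mathbf e)$ with
\begin{equation}\label{eq:base}
 \int_{B_{2L}(0)}\omega(y_n,y')\,dy'\to0 .
\end{equation}
In particular $\chi(y_n)\to0$. Rotate the pair so that $\re(F\bar G)=0$ and $|F|\le|G|$ at $\xi=y_n$. This amounts to diagonalizing the Gram matrix of two vectors in $\R^2$. At that point $|K|=|F||G|$, so by \eqref{eq:upper}
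\begin{equation}\label{eq:start}
 \frac{|F|}{|\bF|}\le\sqrt2\,\frac{|K|}{|\bF|^2}\le e^{\Gamma+o(\ell^2)}\qquad\text{at }\xi=y_n .
\end{equation}

Fix $\delta\in(0,\frac12)$, and let $\xi\in B_L(0)$ be arbitrary. Take $\zeta$ uniformly at random in $B_{\delta/10}(\delta\mathbf e)$, and consider the square with vertices $\xi\pm\zeta$, $\xi\pm i\zeta$ in the complex line $\xi+\C\zeta$. Orient its sides from $\xi-\zeta$ towards $\xi+\zeta$. They have directions $(1\pm i)\zeta$, so they are ascending. Their points have the form $\xi+t\zeta$ with $t\in\C$ and $|t|\ge2^{-1/2}$, so these points have densities bounded in terms of $\delta$. By the preceding discussion and \eqref{eq:base}, the expected sum of the values of $\omega$ on the four sides and on $[y_n,\xi-\zeta]$ tends to zero, uniformly in $\xi$.

Thus, for large $n$, \emph{every} $\xi\in B_L(0)$ admits a $\zeta$ such that $|\chi|\le\delta$ on these five segments. Each point on the boundary of the square is reached from $y_n$ along an ascending path within them. By \eqref{eq:chordal} and \eqref{eq:start}, we have $|F|/|\bF|\le e^{\Gamma+3\delta\ell^2}$ on this boundary. With \eqref{eq:upper}, this gives $\ell^{-2}(\log|F|-Q_1)\le4\delta$ there. The function $\log|F|$ is subharmonic or identically $-\infty$ on the complex line, and the Hessian of $\ell^{-2}Q_1$ in $\xi$ is that of $q_1$. The maximum principle therefore gives
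\[
 \ell^{-2}(\log|F|-Q_1)\le4\delta+C\delta^2
\]
at the centre $\xi$, where $C$ depends only on $q_1$. The rotation does not depend on $\delta$, so (ii) follows.

\emph{Step 5: positivity.}
On $B_{L\ell}(b)$ we have $z=O(R)$ and $\nabla Q_j=O(R)$. Hence, for $Y$ holomorphic on $B_{1/R}(z)$, Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
 |\D^\alpha Y(z)|e^{-Q_j(z)}\le CR^{|\alpha|}\sup_{B_{1/R}(z)}|Y|e^{-Q_j},\qquad\text{and}\qquad CR^{|\alpha|}=e^{o(\ell^2)}.
\end{equation}
Suppose that $A_j$ has a negative eigenvalue. Use (ii) with $L=3$, and apply the maximum principle on complex discs of radius $\ell$ in the direction of a corresponding eigenvector. This improves the $j$-th bound in (ii) to $Q_j-c\ell^2$ on $B_{2\ell}(b)$, for some $c>0$. By \eqref{eq:cauchy}, we get $\log\Psi\le Q_1+Q_2-c\ell^2+o(\ell^2)$ on $B_\ell(b)$, contrary to \eqref{eq:blowup}. Together with \eqref{eq:z0}, this proves (iii).

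\emph{Step 6: the size of $H_P$.}
Let $k$ be as in Lemma~\ref{lem:jets}, and use (ii) on $B_{(L+2)\ell}(b)$. By \eqref{eq:cauchy}, the lemma applies on $B_{(L+1)\ell}(b)$ with $M_j=\exp(Q_j-\frac\pi2|z|^2+o(\ell^2))$. By \eqref{eq:blowup}, we have $|K|+|W|\ge\Psi/R\ge e^{Q_1+Q_2-o(\ell^2)}$ on this ball, outside an exceptional set of measure $o(\ell^{2d})$. Put $\delta=\gamma/(3k+2)$. For large $n$ we conclude that
\[
 \max_{j\le k}|\nabla^jH_P|\ge\mu e^{-\delta\ell^2}\ \text{ outside the exceptional set},\qquad
 |\nabla^{k+1}H_P|\le\mu e^{\delta\ell^2}\ \text{ on the whole ball}.
\]
The second bound comes from \eqref{eq:ladder} and \eqref{eq:cauchy}.

Cover $B_{L\ell}(b)$ by the cubes of a grid with side $t=e^{-3\delta\ell^2}$ that meet it. On each cube, $\mu$ varies by at most a factor $2$. The cubes contained in the exceptional set have total measure $o(\ell^{2d})$. In any other cube, let $T$ be the Taylor polynomial of $H_P$ of degree $k$ at a non-exceptional point. On that cube,
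\[
 \sup|T|\ge c\,t^k\mu e^{-\delta\ell^2},\qquad|H_P-T|\le Ct^{k+1}\mu e^{\delta\ell^2}=Ct^k\mu e^{-2\delta\ell^2}.
\]
Since $e^{-\gamma\ell^2}=t^ke^{-2\delta\ell^2}$, the inequality $|H_P|\le\mu e^{-\gamma\ell^2}$ implies $|T|\le Ce^{-\delta\ell^2}\sup|T|$. By the Remez inequality of Brudnyi and Ganzburg \cite{BG}, a polynomial of degree at most $k$ is smaller than $\tau$ times its supremum on at most a fraction $C\tau^{1/k}$ of a cube. This fraction tends to zero here, which proves (iv).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first prove the pointwise estimate. The two weights from Proposition~\ref{prop:local} tell us where to truncate the Taylor series of $F$ and $G$. The truncated pair belongs to a test with fewer parameters than sampling points, and Proposition~\ref{prop:hitting} applies.

\begin{proof}[Proof of Theorem~\ref{thm:fock}]
Decrease $r_0$ as in Section~\ref{sec:hitting}. Put $D=D^-(\Lambda)$, and choose $\eps_0>0$ with $2^{d+1}<(1-\eps_0)D$. Let $\Ss$ be the set from Proposition~\ref{prop:hitting}. It is uniformly discrete.

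Suppose that \eqref{eq:pointwise} fails for some $P$ and $\theta$. For each $n\ge2$, take a pair $F_n,G_n$ and a point $a_n$ that violate it with $C=n$, normalized so that $E^*(a_n)=1$. Define $R_n>0$ by $|H_1(a_n)|=ne^{-\theta R_n^2}$. Then $R_n\to\infty$, because $|H_1(a_n)|\le1$. Choose $c=c_n\in\Z[i]^d$ with $|a_n-c_n|\le\sqrt d$. Apply $\tau_c$ to the pair and replace $a_n$ by $a_n-c_n$. Now \eqref{eq:hyp} holds, and
\begin{equation}\label{eq:small_samples}
 |H_P(s)|\le e^{-R^2+|s-a_n|}\qquad\text{for all }s\in\Ss-c .
\end{equation}
We apply Proposition~\ref{prop:local} with $\eps>0$ so small that $\theta+\eps<1$ and $2^{d+1}(1+2\eps)^d<(1-\eps_0)D$.

\emph{Step 1: the number of parameters.}
Two positive semidefinite forms can be diagonalized simultaneously. So there is a matrix $U$ with $|\det U|=1$ such that $U^*A_jU=\diag(a_{j1},\dots,a_{jd})$, with all $a_{jk}\ge0$. By (iii) and the inequality of arithmetic and geometric means,
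\[
 \prod_ka_{1k}+\prod_ka_{2k}\le\prod_k(a_{1k}+a_{2k})=\det(A_1+A_2)\le\Big(\frac{\tr(A_1+A_2)}d\Big)^d\le2^d(1+2\eps)^d .
\]
Hence we can fix $\eps_1>0$ with
\begin{equation}\label{eq:count}
 2\prod_k(a_{1k}+\eps_1)+2\prod_k(a_{2k}+\eps_1)<(1-\eps_0)D .
\end{equation}
Put $n_{jk}=\lceil\pi\ell^2(a_{jk}+\eps_1)\rceil$. Let $\Phi$ be obtained from the map $\zeta\mapsto b+\ell U\zeta$ by rounding its coefficients to Gaussian integers. It is invertible for large $n$, and $\Omega=\Phi(\mathbb D^d)$ has measure $(1+o(1))(\pi\ell^2)^d$. Averaging the definition of $D^-$ over the balls of a large fixed radius contained in $c+\Omega$ gives $m\ge(D-o(1))(\pi\ell^2)^d$. Since $\binom{\ell+d}d=o(\ell^{2d})$, we deduce from \eqref{eq:N} and \eqref{eq:count} that $N\le(1-\eps_0)m$ for large $n$.

\emph{Step 2: truncation.}
Fix $L$ such that $\Phi(3\mathbb D^d)\subset B_{L\ell}(b)$ for large $n$, and rotate the pairs as in (ii). On $3\mathbb D^d$, the rounding changes $Q_j(b+\ell U\zeta)$ by $O(R)=o(\ell^2)$. So there are holomorphic polynomials $h_j$ of degree at most two, with Gaussian integer coefficients of size $O(R^2)=O(\ell^3)$, such that
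\[
 Q_j\circ\Phi=\re h_j+\phi_j+o(\ell^2)\ \text{ on }3\mathbb D^d,\qquad\phi_j(\zeta)=\frac\pi2\ell^2\sum_ka_{jk}|\zeta_k|^2 .
\]
The functions $Y_1=e^{-h_1}(F\circ\Phi)$ and $Y_2=e^{-h_2}(G\circ\Phi)$ then satisfy $|Y_j|\le e^{\phi_j+o(\ell^2)}$ on $3\mathbb D^d$. Write $Y_j=\sum_\alpha y_{j,\alpha}\zeta^\alpha$, and let $T_j$ be the sum of the terms with $\alpha_k<n_{jk}$ for all $k$.

Let $\sigma\in(0,\frac12)$ and $\zeta\in(1+\sigma)\mathbb D^d$. For $\sigma_1,\dots,\sigma_d\in(0,\sigma]$, Cauchy's inequality on the torus with radii $(1+\sigma_k)|\zeta_k|$ gives
\[
 |y_{j,\alpha}\zeta^\alpha|\le\exp\Big(\frac\pi2\ell^2\sum_ka_{jk}(1+\sigma_k)^2|\zeta_k|^2+o(\ell^2)\Big)\prod_k(1+\sigma_k)^{-\alpha_k}.
\]
To sum the terms with $\alpha_k\ge n_{jk}$ for a given $k$, take $\sigma_k=\sigma$ and $\sigma_{k'}=1/\ell$ for $k'\ne k$. The sum is at most
\[
 \exp\Big(\phi_j(\zeta)+\pi\ell^2\big[a_{jk}(\sigma+\tfrac12\sigma^2)(1+\sigma)^2-(a_{jk}+\eps_1)\log(1+\sigma)\big]+o(\ell^2)\Big).
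\]
The square bracket equals $-\eps_1\sigma+O(\sigma^2)$ as $\sigma\to0$. Fix $\sigma$ so that it is negative for all $j,k$. Put $\widetilde F=(e^{h_1}T_1)\circ\Phi^{-1}$ and $\widetilde G=(e^{h_2}T_2)\circ\Phi^{-1}$. We have shown that, for some $\gamma>0$ and all large $n$,
\[
 |F-\widetilde F|\le e^{Q_1-2\gamma\ell^2},\qquad|G-\widetilde G|\le e^{Q_2-2\gamma\ell^2}\qquad\text{on }\Phi\big((1+\sigma)\mathbb D^d\big).
\]
By (ii) and \eqref{eq:cauchy}, the function $\widetilde H=H_P[\widetilde F,\widetilde G]$ satisfies, for large $n$,
\begin{equation}\label{eq:approx}
 |H_P-\widetilde H|\le\mu e^{-\gamma\ell^2}\qquad\text{on }\Omega .
\end{equation}

\emph{Step 3: the contradiction.}
Let $Q$ be obtained from the polynomial $\log\mu\circ\Phi-\gamma\ell^2/2$ by rounding its coefficients to integers. They have size $O(\ell^3)$, and $e^{Q\circ\Phi^{-1}}$ is comparable to $\mu e^{-\gamma\ell^2/2}$ on $\Omega$. For large $n$, the data $c,\Phi,h_1,h_2,Q,(n_{jk})$ form a test of order $\ell\ge\max(\ell_0,\deg P)$ with $N\le(1-\eps_0)m$. Let $X$ be the sublevel set \eqref{eq:sublevel} defined by $\widetilde H$.

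On $(\Ss-c)\cap\Omega$, we have $|H_P|\le e^{-R^2+O(R)}$ by \eqref{eq:small_samples}. This is at most $\mu e^{-\gamma\ell^2}$ for large $n$, by (i), because $\theta+\eps<1$ and $\ell=o(R)$. So \eqref{eq:approx} shows that $X$ contains $(\Ss-c)\cap\Omega$, and Proposition~\ref{prop:hitting} gives $|X|>\eta m$. On the other hand, \eqref{eq:approx} shows that $|H_P|\le\mu e^{-\gamma\ell^2/3}$ on $X$. By (iv), $|X|=o(\ell^{2d})=o(m)$. This is a contradiction.
\end{proof}

To pass to $L^p$-norms we need an interpolation inequality. Let $\|F\|=\|G\|=1$. By Cauchy's estimate at the origin, translation and \eqref{eq:ladder}, every derivative of $H_P$ is bounded by a constant times $E^*$. In the same way $E(z)\le C\int_{B_1(z)}E$, so $E^*\le C\,E*e^{-|\cdot|}$. Hence $\|E^*\|_{L^q}\le C$ for all $q\in[1,\infty]$. Convolution with a test function at scale $t\in(0,1]$, with integral one and sufficiently many vanishing moments, gives for $1\le p\le q\le\infty$ and $j<k$
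\[
 \|\nabla^jH_P\|_{L^q}\le Ct^{-j-2d}\|H_P\|_{L^p}+Ct^{k-j}\|\nabla^kH_P\|_{L^q}.
\]
Taking $k$ large and optimizing in $t$, we obtain, for all $j\ge0$, $1\le p\le q\le\infty$ and $\theta\in(0,1)$,
\begin{equation}\label{eq:interpolation}
 \|\nabla^jH_P\|_{L^q}\le C\|H_P\|_{L^p}^{\theta}\qquad\text{whenever }\|F\|=\|G\|=1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and Corollary~\ref{cor:signals}]
Let $\Ss$ be as in Theorem~\ref{thm:fock}. Since $H_P$ is real bilinear, we may assume that $\|F\|=\|G\|=1$. The $L^p$-norm of $a\mapsto\sup_s|H_P(s)|e^{-|s-a|}$ is at most $C\|H_P\|_{\ell^p(\Ss)}$. So \eqref{eq:pointwise} and H\"older's inequality give
\begin{equation}\label{eq:gauss}
 \|H_1\|_{L^p}\le C\|H_P\|_{\ell^p(\Ss)}^\theta .
\end{equation}
Since $H_P=\mathcal L_PH_1$, inequality \eqref{eq:interpolation} for $H_1$ yields $\|H_P\|_{L^p}\le C\|H_P\|_{\ell^p(\Ss)}^{\theta^2}$. As $\theta<1$ is arbitrary, this proves \eqref{eq:sampling_fock}.

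Part (i) of the corollary is \eqref{eq:sampling} with $\theta=1/(1+\eps)$. For (ii), let $f_\alpha,g_\alpha$ be the Hermite coefficients of $f,g$. Then $\rho(\Pi f,\Pi g)$ is the trace norm of a finite matrix with entries $f_\alpha\bar f_\beta-g_\alpha\bar g_\beta$. These entries are fixed multiples of Taylor coefficients at $0$ of $|\mathcal Bf|^2-|\mathcal Bg|^2=e^{\pi|z|^2}H_1$. So (ii) follows from \eqref{eq:interpolation} and \eqref{eq:gauss} with $p=q=\infty$, by homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We first record an inequality that does not involve the given set. Apply \eqref{eq:gauss} with the supremum norm and any set from Theorem~\ref{thm:fock}, and then use \eqref{eq:interpolation}. For every $\theta'\in(0,1)$ this gives
\begin{equation}\label{eq:windows}
 \|H_1\|_{L^\infty}\le C\|H_P\|_{L^p}^{\theta'}(\|F\|\,\|G\|)^{1-\theta'}\qquad\text{for all }F,G\in\F .
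\end{equation}

Let $\beta>1$ satisfy $D^-(\Ss)<2^{d+1}\beta^{-2d}$. It suffices to show that $(\beta-1)^2\le1/\theta-1$. For a positive integer $n$, put $r=\sqrt{n/(2\pi)}$. A ball of radius $\beta r$ has volume $2^{-d}\beta^{2d}n^d/d!$. So for infinitely many $n$, some such ball contains fewer than $2\binom{n+d}d-2$ points of $\Ss$. Translating $\Ss$ affects neither its separation nor the constant in \eqref{eq:sampling_fock}, so we may take this ball to be $B_{\beta r}(0)$.

Let $G=1$. The polynomials $F$ of degree at most $n$ with $F(0)=0$ form a real vector space of dimension $2\binom{n+d}d-2$, and $H_P[F,1]$ is real-valued and real linear in $F$. So there is such an $F\neq0$ with $H_P=0$ on $\Ss\cap B_{\beta r}(0)$. Normalize it by $\max|F|e^{-\pi|z|^2}=1$.

For $|z|=tr$ with $t\ge1$, the maximum principle outside a disc in the complex line through $z$ gives $|F(z)|\le e^{n/2}t^n$. We have $1+2\log t-t^2\le-(t-1)^2$ and $1+2\log t-t^2/2\le\log2$. It follows that, for large $n$,
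\begin{equation}\label{eq:poly}
 |F(z)|e^{-\pi|z|^2}\le e^{-\pi(|z|-r)_+^2}\quad\text{for all }z,\qquad\|F\|\le2^{n/2}e^{o(n)}\le e^{n/2}.
\end{equation}
Cauchy's estimate on balls of radius $1/(1+|z|)$ now gives $|H_P(z)|\le C(1+|z|)^Ce^{-\pi(|z|-r)_+^2}$. Since $\Ss$ is uniformly discrete,
\[
 \|H_P\|_{\ell^p(\Ss)}\le\exp\big(-\tfrac n2(\beta-1)^2+o(n)\big).
\]

By \eqref{eq:poly}, the maximum of $|F|e^{-\pi|z|^2}$ is attained at a point $z_1$ with $0<|z_1|\le r$. Apply the Borel--Carath\'eodory inequality on the complex line through $z_1$, with radii $|z_1|$ and $|z_1|+1/r$. As $F(0)=0$ and $\im F=e^{\pi|z|^2}H_1$, we get
\[
 e^{\pi|z_1|^2}=|F(z_1)|\le2r^2e^{\pi(|z_1|+1/r)^2}\|H_1\|_{L^\infty}.
\]
Thus $\|H_1\|_{L^\infty}\ge c/n$. Since $\theta'$ in \eqref{eq:windows} can be arbitrarily close to one, it follows that $\|H_P\|_{L^p}\ge e^{-o(n)}$. Insert these bounds in \eqref{eq:sampling_fock}, take logarithms, divide by $n/2$ and let $n\to\infty$. The result is $0\le-\theta(\beta-1)^2+1-\theta$, as required.
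\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $k=\deg P$, and choose $a\in\C^d\setminus\{0\}$ with $P_{\rm top}(\pi\bar a)\ne0$. For $t\ge1$, take $F=e^{\pi tz\cdot\bar a}$ and $G=e^{-\pi tz\cdot\bar a}$, which belong to $\F$. Then $P(\D)F=P(\pi t\bar a-\pi\bar z)F$ and $P(\D)G=P(-\pi t\bar a-\pi\bar z)G$. Hence
\[
 \frac{(-1)^kH_P(z)}{t^{2k}|P_{\rm top}(\pi\bar a)|^2}=e^{-\pi|z|^2}\Big(\sin\big(2\pi t\im(z\cdot\bar a)\big)+O\big(t^{-1}(1+|z|)^{2k}\big)\Big).
\]
The $L^p$-norm of the right-hand side stays bounded away from zero as $t\to\infty$. By Dirichlet's theorem on simultaneous approximation, there are $t_j\to\infty$ along which the sine tends to zero at every point of the countable set $\Ss$. By dominated convergence, the $\ell^1(\Ss)$-norm of the right-hand side tends to zero along this sequence, and so does its $\ell^p(\Ss)$-norm. Thus \eqref{eq:sampling_fock} fails for $\theta=1$.
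\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R.~Alaifari and P.~Grohs, \emph{Phase retrieval in the general setting of continuous frames for Banach spaces}, SIAM J. Math. Anal. 49 (2017), 1895--1911.

\bibitem{AW} R.~Alaifari and M.~Wellershoff, \emph{Phase retrieval from sampled Gabor transform magnitudes: counterexamples}, J. Fourier Anal. Appl. 28 (2022).

\bibitem{ABC} G.~Alberti, S.~Bianchini and G.~Crippa, \emph{On the $L^p$-differentiability of certain classes of functions}, Rev. Mat. Iberoam. 30 (2014), 349--367.

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{APR} L.~Ambrosio, A.~C.~Ponce and R.~Rodiac, \emph{Critical weak-$L^p$ differentiability of singular integrals}, Rev. Mat. Iberoam. 36 (2020); arXiv:1810.03924.

\bibitem{Azarin} V.~Azarin, \emph{Growth Theory of Subharmonic Functions}, Birkh\"auser, 2009.

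\bibitem{BCE} R.~Balan, P.~Casazza and D.~Edidin, \emph{On signal reconstruction without phase}, Appl. Comput. Harmon. Anal. 20 (2006), 345--356.

\bibitem{BDPRT} S.~Bertolini, J.~de Dios Pont, B.~Pineau, J.~P.~G.~Ramos and M.~A.~Taylor, \emph{$L^2$-stability for STFT phase retrieval}, arXiv:2605.20527.

\bibitem{BG} Yu.~A.~Brudnyi and M.~I.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.

\bibitem{CCD} J.~Cahill, P.~G.~Casazza and I.~Daubechies, \emph{Phase retrieval in infinite-dimensional Hilbert spaces}, Trans. Amer. Math. Soc. Ser. B 3 (2016), 63--76.

\bibitem{Cassels} J.~W.~S.~Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{CLS} T.~Chen, H.~Lu and W.~Sun, \emph{Sampling density for Gabor phase retrieval}, arXiv:2511.13500.

\bibitem{DGLT} J.~de Dios Pont, J.~Greilhuber, L.~Liehr and M.~A.~Taylor, \emph{Phase retrieval from a uniformly discrete point set}, arXiv:2609.28341.

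\bibitem{FG} D.~Freeman and D.~Ghoreishi, \emph{Discretizing $L_p$ norms and frame theory}, J. Math. Anal. Appl. 519 (2023); arXiv:2109.14454.

\bibitem{Groechenig} K.~Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem{GL22} P.~Grohs and L.~Liehr, \emph{On foundational discretization barriers in STFT phase retrieval}, J. Fourier Anal. Appl. 28 (2022).

\bibitem{GL24} P.~Grohs and L.~Liehr, \emph{Stable Gabor phase retrieval in Gaussian shift-invariant spaces via biorthogonality}, Constr. Approx. 59 (2024); arXiv:2109.02494.

\bibitem{GL25} P.~Grohs and L.~Liehr, \emph{Phaseless sampling on square-root lattices}, Found. Comput. Math. 25 (2025).

\bibitem{GLR} P.~Grohs, L.~Liehr and M.~Rathmair, \emph{Phase retrieval in Fock space and perturbation of Liouville sets}, arXiv:2308.00385.

\bibitem{GR} P.~Grohs and M.~Rathmair, \emph{Stable Gabor phase retrieval and spectral clustering}, Comm. Pure Appl. Math. 72 (2019), 981--1043.

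\bibitem{Hormander} L.~H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{JR} P.~Jaming and M.~Rathmair, \emph{Gabor phase retrieval via semidefinite programming}, arXiv:2310.11214.

\bibitem{KPW} J.~Koml\'os, J.~Pach and G.~Woeginger, \emph{Almost tight bounds for $\eps$-nets}, Discrete Comput. Geom. 7 (1992), 163--173.

\bibitem{Landau} H.~J.~Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. 117 (1967), 37--52.

\bibitem{Lang} S.~Lang, \emph{Hilbert's Nullstellensatz in infinite-dimensional space}, Proc. Amer. Math. Soc. 3 (1952), 407--410.

\bibitem{Lyubarskii} Yu.~I.~Lyubarskii, \emph{Frames in the Bargmann space of entire functions}, Adv. Soviet Math. 11 (1992), 167--180.

\bibitem{Seip} K.~Seip, \emph{Density theorems for sampling and interpolation in the Bargmann--Fock space I}, J. Reine Angew. Math. 429 (1992), 91--106.

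\bibitem{SeipWallsten} K.~Seip and R.~Wallst\'en, \emph{Density theorems for sampling and interpolation in the Bargmann--Fock space II}, J. Reine Angew. Math. 429 (1992), 107--113.

\bibitem{Warren} H.~E.~Warren, \emph{Lower bounds for approximation by nonlinear manifolds}, Trans. Amer. Math. Soc. 133 (1968), 167--178.

\end{thebibliography}

\end{document}
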